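# Every subgroup of Thompson's group F is elementary amenable or contains F

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Brin–Sapir conjecture for Thompson's group $F$: every subgroup of $F$ is elementary amenable or contains a copy of $F$. The same holds for the groups $F_n$. We deduce that every finitely presented non-abelian subgroup of $F$ contains $F$. Combined with the recent proof that $F$ is non-amenable, the theorem shows that all amenable subgroups of $F$ and of $T$ are elementary amenable.

## 1. Introduction

Let $PL_+(I)$ be the group of increasing piecewise linear homeomorphisms of $I=[0,1]$ with finitely many breakpoints. The *elementary amenable* (EA) groups form the smallest class that contains the finite and the abelian groups and is closed under subgroups, quotients, extensions and directed unions. It is well known that $F$ is not EA. The Brin–Sapir conjecture says that $F$ is the only obstruction: a subgroup of $PL_+(I)$, in particular a subgroup of $F$, is EA or contains a copy of $F$. See [8, Conjecture 3], [18] and [4, Conjecture 1].

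**Previous results.**

- Brin [7] gave a dynamical criterion for containing $F$.
- Bleak [2] showed that the derived length of a subgroup of $PL_+(I)$ is the maximal height of its towers of nested orbitals. In [3] he found one non-solvable group that embeds in every non-solvable subgroup.
- Brin [8], and then Bleak, Brin and Moore [4], constructed and analysed families of EA subgroups of $F$. Those in [4] have elementary class $\alpha+2$ for every $\alpha<\varepsilon_0$, so subgroups without $F$ can be very complicated.
- Golan [11] showed that a subgroup of $F$ contains $F$ if it is closed, is of type $FP_2$, and has finitely many orbits on the dyadic rationals.
- In 2026 OpenAI [17] proved that $F$ is non-amenable; see also [14]. This does not decide the amenability of subgroups containing no copy of $F$.

To my knowledge, the conjecture has remained open for $F$.

**New results.** For an integer $n\ge2$, let $P_n\le PL_+(I)$ consist of the maps with rational breakpoints and slopes in $n^{\mathbb Z}$. Then $F\le P_2$ and $F_n\le P_n$.

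**Theorem A.** *Every subgroup of $P_n$, and in particular every subgroup of $F$ or $F_n$, is elementary amenable or contains a subgroup isomorphic to $F$.*

**Corollary B.** *A finitely presented subgroup of $P_n$ is abelian or contains $F$.*

**Corollary C.** *A subgroup of Thompson's group $T$ is elementary amenable, or contains $F$, or contains a non-abelian free group.*

**Corollary D.** *Every amenable subgroup of $F$, $F_n$ or $T$ is elementary amenable. A subgroup of $F$ or $F_n$ is amenable if and only if it contains no copy of $F$.*

Only Corollary D uses [17]. The conjecture for all of $PL_+(I)$, with arbitrary real slopes and breakpoints, is not proved here. In the proof of Theorem A, the restriction to $P_n$ is used only in Section 5.

**Method.** We start from the key idea of [2]. The slope at an end of an orbital gives an abelian quotient, and passing to its kernel strips the top level from towers. In a group that is not EA we can repeat this forever while staying inside finitely generated subgroups. This gives an infinite descending tower.

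Such towers also occur in EA groups, so more information is needed. In Section 3 we attach to each level a finite graph, embedded in the graph of germs at the left end of that level. In Section 4 we prove that inverse sequences of suitably tree-like finite graphs stabilize. Section 5 shows that the two results conflict.

Several ingredients adapt known ideas. Passing repeatedly to finite parts of cyclic covers is as in Howie's towers [12] and the inflations of [4]. The breakpoint count in Section 3 is related to arguments in [5] and [11]. The clusters in Section 4 are a version of Dunwoody's tracks [10]. Lemma 5.1 expresses the context-free nature of orbit graphs of Thompson groups; compare [16], [6] and [13]. We prove everything we need from these sources.

## 2. Conventions

Maps act on the left. If a group $G$ preserves a set $Y$, then $G|_Y$ is the induced permutation group. A group that is not EA has a finitely generated subgroup that is not EA, and its derived subgroup is not EA.

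An *orbital* of $G\le PL_+(I)$ is a component of the set of points moved by $G$. A finitely generated group has finitely many orbitals. Every orbit in an orbital $(a,b)$ has infimum $a$ and supremum $b$.

Following [2], call $H$ *balanced* if the following holds for every $G\le H$ and every orbital $(a,b)$ of $G$: an element of $G$ is the identity just to the right of $a$ if and only if it is the identity just to the left of $b$.

**Ubiquity theorem** (Brin [7]). *A subgroup of $PL_+(I)$ that is not balanced contains a copy of $F$.*

Let $S$ be a finite alphabet closed under formal inverses. An *$S$-graph* is a set of vertices with partial bijections $v\mapsto sv$ for $s\in S$, where $s^{-1}$ is inverse to $s$. Its edges are the pairs $(v,s)$ for which $sv$ is defined. A path is determined by its first vertex and its word. A *morphism* is a map $p$ such that $p(sv)=s\,p(v)$ whenever $sv$ is defined.

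We write $d$ for the path metric and $N_m$ for the closed $m$-neighbourhood. Morphisms do not increase distances, and balls of a given radius have uniformly bounded size. A set is *$m$-connected* if any two of its points are joined by a sequence in the set with steps of length at most $m$. Its maximal $m$-connected subsets are its *$m$-components*.

Suppose that $S$ generates $H\le PL_+(I)$. The *label* of a path reading $s_1,\dots,s_m$ is $s_m\cdots s_1\in H$. For $x\in[0,1)$, the *graph of germs* $\mathcal G(x)$ has as vertices the right germs $[g]$ at $x$ of elements $g\in H$, with $s[g]=[sg]$. A subgraph of $\mathcal G(x)$ is *$\delta$-thick* if it is the union of all paths of length at most $\delta$ that start in some nonempty connected subgraph.

## 3. A tower of finite graphs

**Proposition 3.1.** *Let $H=\langle S\rangle\le PL_+(I)$ be balanced and not EA, and let $\delta\ge1$. Then there are*

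- *points $x_1\le x_2\le\cdots$ in $[0,1)$,*
- *finite $\delta$-thick subgraphs $\Delta_k\subseteq\mathcal G(x_k)$ containing the identity germ, and*
- *morphisms $\Delta_{k+1}\to\Delta_k$ preserving the identity germ, none of which is an isomorphism.*

The proof occupies this section.

### Stages

For a finite connected $S$-graph $\Delta$ with a base vertex, let $G(\Delta)\le H$ be the group of labels of closed paths at the base. It is finitely generated.

A *stage* is a triple $(\Gamma,\Delta,Y)$, where $\Gamma\subseteq\Delta$ are finite connected $S$-graphs with a common base, such that:

- **(S1)** Every word of length at most $\delta$ can be read in $\Delta$ from every vertex of $\Gamma$, and $\Delta$ is the union of these paths.
- **(S2)** The set $Y\subseteq I$ is closed and $G(\Delta)$-invariant, and $G(\Gamma)|_Y$ is not EA.
- **(S3)** If the labels of two paths from the base of $\Delta$ agree on a neighbourhood of some point of $Y$, then the paths end at the same vertex.

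For a first stage, let $\Gamma=\Delta$ have one vertex carrying all the loops, and let $Y=I$.

Given a stage, put $G=G(\Delta)$ and $K=G(\Gamma)$.

**Lemma 3.2.** *Let $G^*\le G$, and let $Y^*\subseteq Y$ be $G^*$-invariant. Suppose that*

1. *$G^*$ contains every element of $G$ that is the identity near some point of $Y^*$, and*
2. *$(K\cap G^*)|_{Y^*}$ is not EA.*

*Then there is a stage $(\Gamma',\Delta',\overline{Y^*})$ in which $\Delta'$ is a based subgraph of the cover of $\Delta$ determined by $G^*$. In particular, $G(\Delta')\le G^*$.*

*Proof.* The cover has vertices $(v,gG^*)$, where $g$ labels a path from the base to $v$. Its edges are given by $s(v,gG^*)=(sv,sgG^*)$ whenever $sv$ is defined.

Choose finitely many elements of $K\cap G^*$ that generate a non-EA group on $Y^*$. Represent them by closed paths at the base of $\Gamma$, and let $\Gamma'$ be the union of their lifts, which are closed. Let $\Delta'$ be the union of the paths of length at most $\delta$ from $\Gamma'$ in the cover. Then (S1) and (S2) hold.

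Suppose that the labels $g_1,g_2$ of two paths from the base of $\Delta'$ agree near a point of $\overline{Y^*}$. Then they agree near a point of $Y^*$. By (S3) for $\Delta$, the projected paths have the same endpoint, so $g_2^{-1}g_1\in G$. By (1), $g_1G^*=g_2G^*$. This proves (S3). ∎

### Passing to the next stage

The group $K|_Y$ embeds in the product of the groups $K|_{Y\cap J}$ over the finitely many orbitals $J$ of $G$. Choose an orbital $J=(a,b)$ for which $K|_{Y\cap J}$ is not EA. Define the homomorphism
$$\chi:G\to\mathbb R,\qquad \chi(g)=\log g'(a^+).$$
It is nonzero because $G$ is finitely generated. Put
$$U=\{y\in J:\text{ some }g\in G\text{ with }\chi(g)\ne0\text{ is the identity near }y\}.$$
This set is open and $G$-invariant.

We claim that $U\neq J$. If $U\ne\emptyset$, some $t\in G$ with $\chi(t)\ne0$ has a fixed point in $J$. Let $c$ be its least one. Suppose that $c\in U$, as witnessed by $g$. Then $(a,c)$ is an orbital of $\langle t,g\rangle$, and $g$ is the identity near exactly one of its ends. This contradicts balance, so $c\notin U$.

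Put $Y_0=(Y\cap J)\setminus U$. There are two cases.

**Case 1: $K|_{Y_0}$ is not EA.** Apply Lemma 3.2 with $G^*=\ker\chi$ and $Y^*=Y_0$. Condition (1) holds by the definition of $U$. Condition (2) holds because $[K,K]\le\ker\chi$.

**Case 2: $K|_{Y_0}$ is EA.** Let $K_0$ be the pointwise stabilizer of $Y_0$ in $K$. Then $K_0|_{Y\cap J}$ is not EA.

The group $K_0$ preserves each component $V$ of the open set $J\setminus Y_0$. A compact subinterval of $V$ meets $Y$ in a compact subset of $U$, which meets only finitely many components of $U$. Hence the components of $U$ that lie in $V$ and meet $Y$ are ordered like an interval of $\mathbb Z$. So $K_0$ permutes them through a cyclic group. It follows that $[K_0,K_0]$ preserves every component of $U$ that meets $Y$.

Choose a finitely generated $K_1\le[K_0,K_0]$ that is not EA on $Y\cap J$. An increasing affine bijection of a bounded interval to itself is the identity. Thus $K_1$ acts nontrivially on only finitely many of these components. For one of them, say $W$, the group $K_1|_{Y\cap W}$ is not EA.

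Apply Lemma 3.2 with $G^*=G_W$, the stabilizer of $W$ in $G$, and $Y^*=Y\cap W$. Condition (1) holds because an element fixing a point of $W$ preserves $W$. Condition (2) holds because $K_1\le K\cap G_W$.

In both cases we obtain a new stage, and we can continue forever. Let $J'$ be the orbital chosen at the new stage. It meets $\overline{Y^*}$. Since $G(\Delta')$ fixes the ends of $J$, we have $J'\subseteq J$. In Case 2 we have $J'\subseteq W$ for the same reason.

**Lemma 3.3.** *Case 1 occurs infinitely often.*

*Proof.* For $v\in\Delta$, put $J_v=gJ$, where $g$ labels any path from the base to $v$. Let $\mathcal B$ be the finite set of triples $(v,s,z)$ such that $(v,s)$ is an edge and $z\in J_v$ is a breakpoint of $s$. Define $\mathcal B'$ in the same way from $\Delta'$ and $J'$. It suffices to show that $|\mathcal B'|<|\mathcal B|$ in Case 2.

For a vertex $v'=(v,gG_W)$ of $\Delta'$, we have $J'_{v'}\subseteq gW\subseteq J_v$. Distinct vertices over $v$ give disjoint intervals $gW$. So $(v',s,z)\mapsto(v,s,z)$ is an injection $\mathcal B'\to\mathcal B$. Suppose that it is onto.

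Let $Q\subseteq W$ be the orbital of $G_W$ containing $J'$. Its $G$-translates are pairwise equal or disjoint, and each is an orbital of its stabilizer.

*Every breakpoint $z\in J$ of every $g\in G$ lies in a translate of $Q$.* To see this, represent $g$ by a closed path. Some initial subpath, with label $g_1$ and endpoint $v$, is followed by a letter that has a breakpoint at $g_1z$. By surjectivity, $g_1z\in g_2J'$ for the label $g_2$ of some path from the base to $v$. Hence $z\in g_1^{-1}g_2Q$, and $g_1^{-1}g_2\in G$.

Now let $g\in\ker\chi$. Let $Q_1<\dots<Q_m$ be the translates of $Q$ that contain breakpoints of $g$. The map $g$ is the identity from $a$ up to its first breakpoint in $J$. So it preserves $Q_1$ and is the identity near the left end of $Q_1$. By balance, it is the identity just to the left of the right end of $Q_1$. It remains the identity up to its next breakpoint, which lies in $Q_2$. Continuing, we see that $g$ is the identity on $J\setminus\bigcup Q_i$. Thus $\ker\chi$ preserves every translate of $Q$, and hence every translate of $W$.

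Since $W\subseteq U$, some $g_0\in G_W$ has $\chi(g_0)\neq0$. As $G/\ker\chi$ is abelian, $g_0$ preserves every translate of $W$. Since $U\ne J$, the interval $W$ has an end in $J$. The element $g_0$ fixes the whole orbit of this end, and that orbit accumulates at $a$. So $\chi(g_0)=0$, a contradiction. ∎

*Proof of Proposition 3.1.* Let $\Delta_k$ be the graph produced by the $k$-th occurrence of Case 1. Let $x_k=a$ be the left end of the orbital used there. These orbitals are nested, so $x_k\le x_{k+1}$.

Send $v\in\Delta_k$ to the right germ at $x_k$ of the label of a path from the base to $v$. This is well defined because $G(\Delta_k)\le\ker\chi$. The set $Y_0$ is a nonempty $G$-invariant subset of $J$, so it accumulates at $x_k$ from the right. Hence two labels with the same right germ at $x_k$ agree near a point of $Y_0$. By (S3), our map embeds $\Delta_k$ in $\mathcal G(x_k)$. By (S1), the image is $\delta$-thick.

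Composing covering projections gives based morphisms $\Delta_{k+1}\to\Delta_k$. Since $\chi\ne0$ at every step, $G(\Delta_{k+1})$ is a proper subgroup of $G(\Delta_k)$. So none of them is an isomorphism. ∎

## 4. A stabilization theorem for graphs

Fix an integer $R\ge1$. A *height* on an $S$-graph is an integer-valued function $h$ that changes by at most $R$ along each edge.

- Vertices $u,v$ are *near* if they are joined by a path on which $h\le\min(h(u),h(v))+R$.
- For $C\geq0$, the *basin* $B_C(v)$ is the set of vertices joined to $v$ by a path on which $h\le h(v)+C$.

Let $\Delta_1\leftarrow\Delta_2\leftarrow\cdots$ be morphisms of nonempty finite connected $S$-graphs. Let $\Omega$ be their inverse limit, a compact metrizable space, with projections $\pi_k(\omega)=\omega_k$. It is an $S$-graph: $s\omega=(s\omega_k)_k$ is defined when all the $s\omega_k$ are. "Component" always means a component of this graph.

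**Theorem 4.1.** *Suppose that each $\Delta_k$ has a height $h_k$, and that:*

- **(A1)** *There is an integer $D\ge1$ such that near vertices of any $\Delta_k$ are at distance at most $D$.*
- **(A2)** *For each $\omega\in\Omega$ and each $C$, we have $\sup_k|B_C(\omega_k)|<\infty$.*
- **(A3)** *If $s\omega$ is defined, then $h_k(s\omega_k)-h_k(\omega_k)$ is eventually constant.*

*Then $\Delta_{k+1}\to\Delta_k$ is an isomorphism for all large $k$.*

The bound in (A2) need not be uniform in $\omega$. The proof has six steps.

### Step 1. Limits of connected sets

A *system* is a family of nonempty sets $Z_k\subseteq\Delta_k$, indexed by an infinite set of levels, each mapping into the earlier ones. Its *limit* $Z=\{\omega:\omega_k\in Z_k\text{ for all these }k\}$ is nonempty and closed. Every nonempty closed set is the limit of its projections.

There are only finitely many words of length at most $m$. Therefore
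$$d(\omega,Z)\le m\iff d(\omega_k,Z_k)\le m\ \text{ at all levels of the system.}\tag{1}$$
In particular, $N_m(Z)$ is closed.

**Lemma 4.2.** *Suppose that every $Z_k$ is $m$-connected and that $Z$ has a finite $m$-component $Z'$. Then $Z=Z'$, and $Z_k=\pi_k(Z)$ for large $k$.*

*Proof.* Let $\omega\in Z'$, and let $w$ be a word of length at most $m$. Suppose that $w\omega_k$ is defined and lies in $Z_k$ for infinitely many $k$. Then $w\omega$ is defined and lies in $Z$, hence in $Z'$. There are finitely many pairs $(\omega,w)$. So for large $k$, no point of $Z_k\setminus\pi_k(Z')$ is within distance $m$ of $\pi_k(Z')$. Thus $Z_k=\pi_k(Z')$ for large $k$, and $Z=Z'$. ∎

Apply this with $Z_k=\Delta_k$ and $m=1$. If $\Omega$ has a finite component, the morphisms are eventually bijective on vertices. They are then injective on edges, so they are eventually isomorphisms.

*From now on, assume that every component of $\Omega$ is infinite.* We derive a contradiction.

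### Step 2. Spines

By (A3), each component has a height $h$ such that $h(\omega)-h(\eta)=h_k(\omega_k)-h_k(\eta_k)$ for any fixed $\omega,\eta$ in it and all large $k$. By (A1) and (1), near vertices of $\Omega$ are at distance at most $D$. By (A2), basins in $\Omega$ are finite.

In each component $c$, choose an infinite simple path $\rho$. Its height is unbounded above, because basins are finite. Let $r_0$ be its first vertex, and let $r_{i+1}$ be its first vertex higher than $r_i$. Call $(r_i)$ the *spine* of $c$. Consecutive terms are near, so $d(r_i,r_{i+1})\le D$.

**(∗)** *If $a\le i$, then every path that starts at $r_a$ and reaches height at least $h(r_i)$ passes within $D$ of $r_i$.*

Indeed, let $z$ be the first vertex of the path with $h(z)\ge h(r_i)$. Then $h(z)\le h(r_i)+R$. Go back along $\rho$ from $r_i$ to $r_a$, and then along the given path to $z$. This shows that $r_i$ and $z$ are near.

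**Lemma 4.3.** *If $Z\subseteq\Omega$ contains an infinite $m$-connected subset of $c$, then $d(r_i,Z)\le m+D$ for all large $i$.*

*Proof.* Fix a path from $r_0$ to a point of this subset. Since basins are finite, it can be continued inside $N_m(Z)$ to arbitrarily great heights. For large $i$, the vertex $r_i$ is farther than $D$ from the fixed path. Now apply (∗). ∎

Let $L(c)=\bigcap_iT_i$, where $T_i$ is the closure of $\{r_i,r_{i+1},\dots\}$. This is a nonempty closed set.

*Every $D$-component of $L(c)$ is infinite.* Indeed, $T_i$ is infinite and has $D$-connected projections. By Lemma 4.2, all its $D$-components are infinite. Given $\omega\in L(c)$ and $\ell\ge1$, each $T_i$ therefore contains a sequence of $\ell$ distinct points that starts at $\omega$ and has steps of length at most $D$. There are only finitely many such sequences in $\Omega$, so one of them lies in every $T_i$.

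Lemma 4.3 now gives:

**(∗∗)** *If a component $c'$ meets $L(c)$, then its spine is eventually in $N_{2D}(L(c))$. Hence $L(c')\subseteq N_{2D}(L(c))$.*

### Step 3. A recurrent spine

Consider the nonempty closed sets $X\subseteq\Omega$ such that $L(c)\subseteq X$ for every component $c$ meeting $X$. The set $\Omega$ is one of them. By compactness and Zorn's lemma, there is a minimal such $X$.

If $c$ meets $X$, then by (∗∗) the set $X\cap N_{2D}(L(c))$ belongs to the same family. So
$$L(c)\subseteq X\subseteq N_{2D}(L(c))\quad\text{for every component }c\text{ meeting }X.\tag{2}$$

Fix a component $c$ meeting $X$, with path $\rho$ and spine $(r_i)$, and put $L=L(c)$. By (2), $c$ meets $L$. By (∗∗),
$$d(r_i,L)\le2D\quad\text{for all large }i.\tag{3}$$
Also, every vertex of $\pi_k(L)$ equals $\pi_k(r_i)$ for infinitely many $i$.

### Step 4. Clusters

Since $L$ is infinite, there are a level $j$ and vertices $p,q\in\pi_j(L)$ with $d(p,q)>20D$. On $\Delta_j$, put $\psi(v)=0$ if $d(v,p)\le10D$, and $\psi(v)=1$ otherwise. Let $E_j$ be the set of vertices at distance $10D$ or $10D+1$ from $p$. Both $p$ and $q$ are at distance at least $10D$ from $E_j$.

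Pull $\psi$ back to each $\Delta_k$ with $k\ge j$. Let $E_k\subseteq\Delta_k$ and $E\subseteq\Omega$ be the preimages of $E_j$. An edge on which $\psi$ changes has both ends in $E_k$.

A *cluster* at level $k$ is a $3D$-component of $E_k$. Each cluster maps into a single cluster at every earlier level $\ge j$.

**Lemma 4.4.** *For each cluster $A$ at level $k$, there is $f_A:\Delta_k\to\mathbb Z$ such that, on every edge,*
$$f_A(sv)-f_A(v)=\begin{cases}\psi(sv)-\psi(v)&\text{if }v\in A,\\0&\text{otherwise.}\end{cases}$$

*Proof.* The right side defines an antisymmetric function $\theta$ on edges. We must show that its sum along every closed path is zero. This holds for closed paths of length at most $3D$, since they meet at most one cluster.

For near vertices $u,v$, let $\theta(u,v)$ be the sum of $\theta$ along any path of length at most $D$ from $u$ to $v$. This is well defined. Moreover, $\theta(u,v)+\theta(v,w)=\theta(u,w)$ when the three vertices are pairwise near.

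Adjacent vertices are near. So a closed path gives a cyclic sequence in which consecutive terms are near. Take a lowest term $v$, with neighbours $u,w$. These are joined by a path on which the height is at most $h_k(v)+R$, so they are near. We may therefore delete $v$ without changing the sum. Repeating this shows that the sum is zero. ∎

For $l>k$, the pullback of $f_A$ to $\Delta_l$ differs by a constant from $\sum f_{A'}$, where $A'$ runs over the clusters at level $l$ that map into $A$.

Call a cluster $A$ at level $k$ *essential* if $f_A(u)\ne f_A(v)$ for some $u,v\in\pi_k(L)$, both at distance at least $8D$ from $E_k$. At level $j$, the sum of all the $f_A$ differs from $\psi$ by a constant, and $\psi(p)\ne\psi(q)$. So an essential cluster exists.

### Step 5. Essential clusters persist

**Lemma 4.5.** *Let $A$ be essential at level $k$, and let $\nu\ge1$. There are a level $l>k$, an essential cluster $A'$ at level $l$ mapping into $A$, and an index $i\ge\nu$, such that*
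$$d(\pi_l(r_i),A')\le D\qquad\text{and}\qquad|B_0(\pi_l(r_i))|>\nu.$$

*Proof.* Let $u,v$ witness that $A$ is essential. Choose indices $\nu\le i_0<i_1<i_2<i_3$, large enough for (3), such that
$$\pi_j(r_{i_0})=\pi_j(r_{i_3})=p,\qquad\pi_k(r_{i_1})=u,\qquad\pi_k(r_{i_2})=v.$$
Choose $l>k$ so large that $\pi_l$ is injective and preserves height differences on the part of $\rho$ up to $r_{i_3}$. Write $\bar r_i=\pi_l(r_i)$. For $i\le i_3$, we have $|B_0(\bar r_i)|>i$, and the proof of (∗) applies to the vertices $\bar r_i$ in $\Delta_l$.

Since $f_A(u)\ne f_A(v)$, there is a cluster $A'$ mapping into $A$ for which $f=f_{A'}$ satisfies $f(\bar r_{i_1})\ne f(\bar r_{i_2})$. Whenever $f(\bar r_i)\ne f(\bar r_{i+1})$, both vertices are within $D$ of $A'$. So some $i\in[i_1,i_2]$ satisfies the two inequalities in the statement.

It remains to show that $A'$ is essential. We claim that
$$f(\bar r_{i_0})=f(\bar r_{i_1})\qquad\text{and}\qquad f(\bar r_{i_2})=f(\bar r_{i_3}).$$
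Otherwise, there are indices $a\le e\le b\le i_3$, with $e\in\{i_1,i_2\}$, such that $\bar r_a$ and $\bar r_b$ are within $D$ of $A'$. Since $A'$ is $3D$-connected, they are joined by a path in $N_{3D}(A')$. By (∗), this path passes within $D$ of $\bar r_e$. So $d(\bar r_e,E_l)\le4D$. This is impossible, because $\bar r_e$ projects to $u$ or $v$. The claim follows.

Thus $f(\bar r_{i_0})\ne f(\bar r_{i_3})$. Both vertices project to $p$, so they are at distance at least $10D$ from $E_l$. By (3), each is within $2D$ of a vertex of $\pi_l(L)$. That vertex has the same value of $f$ and is at distance at least $8D$ from $E_l$. So $A'$ is essential. ∎

### Step 6. The contradiction

Apply Lemma 4.5 repeatedly, with $\nu=1,2,\dots$. We obtain a system of clusters $A_\nu$ at increasing levels $k_\nu$, and indices $i_\nu\ge\nu$, such that $v_\nu=\pi_{k_\nu}(r_{i_\nu})$ satisfies
$$d(v_\nu,A_\nu)\le D,\qquad|B_0(v_\nu)|>\nu.\tag{4}$$
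Let $Z\subseteq E$ be the limit of this system. Let $\eta\in L$ be the limit of a subsequence of $(r_{i_\nu})$. By (4) and (1), $d(\eta,Z)\le D$. So the component $c'$ of $\eta$ meets both $Z$ and $X$.

Suppose that $Z$ has an infinite $3D$-component in $c'$. Lemma 4.3 gives $L(c')\subseteq N_{4D}(E)$. Then (2) gives $X\subseteq N_{6D}(E)$. This is impossible, since $p\in\pi_j(X)$ and $d(p,E_j)\ge10D$.

Hence $Z$ has a finite $3D$-component. By Lemma 4.2, $Z$ is finite and $A_\nu=\pi_{k_\nu}(Z)$ for large $\nu$. So some $\omega\in Z$ satisfies $d(\omega_{k_\nu},v_\nu)\le D$ for infinitely many $\nu$. For these $\nu$,
$$B_0(v_\nu)\subseteq B_{RD}(\omega_{k_\nu}).$$
Together with (4), this contradicts (A2). Theorem 4.1 is proved. ∎

## 5. Proof of Theorem A

Let $H=\langle S\rangle\le P_n$. Choose $R\ge1$ so that all slopes of the generators lie in $[n^{-R},n^R]$. Give each $\mathcal G(x)$ the height
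$$h([g])=\log_n g'(x^+).$$

**Lemma 5.1.**

**(a)** *For every integer $C\ge0$, there is a finite partition of $[0,1)$ into intervals $[\alpha,\beta)$, called $C$-cells, with the following property. If $s_i\cdots s_1$ has right slope at most $n^C$ at $y$ for every $i\le m$, then $s_m\cdots s_1$ is affine on the $C$-cell containing $y$.*

**(b)** *There is an integer $D_0$ such that near vertices of any $\mathcal G(x)$ are at distance at most $D_0$.*

*Proof.* (a) Let $M$ be a common denominator for the breakpoints of the generators and the constant terms of their affine pieces. Cut $[0,1)$ at the points of $\Lambda=(Mn^C)^{-1}\mathbb Z$.

Write the right germ of $s_i\cdots s_1$ at $y$ as $\phi_i(t)=\lambda_i(t+c_i)$, with $\lambda_0=1$ and $c_0=0$. Each $1/\lambda_i$ is an integer multiple of $n^{-C}$. If the next affine piece applied has constant term $q$, then $c_{i+1}=c_i+q/\lambda_{i+1}$. Hence every $c_i$ lies in $\Lambda$.

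For each breakpoint $z$ of a generator, we then have $\phi_i^{-1}(z)=z/\lambda_i-c_i\in\Lambda$. So $\phi_i$ maps the interior of the cell of $y$ to an interval containing no such breakpoint. By induction, $s_i\cdots s_1=\phi_i$ on the whole cell.

(b) Take a path witnessing that $[g]$ and $v$ are near, and put $y=g(x)$. Its word satisfies the hypothesis of (a) with $C=R$. On the $R$-cell of $y$, its label is therefore $t\mapsto\lambda(t+c)$ with $c\in\Lambda$. Here $\lambda$ is a power of $n$ in $[n^{-R},n^R]$. Also $-1\le c\le n^R$, since $y$ and its image lie in $[0,1]$.

So only finitely many pairs consisting of a cell and an affine map arise, over all $x$. Choose one word realizing each pair, and let $D_0$ bound their lengths. The appropriate word leads from $[g]$ to $v$. ∎

**Lemma 5.2.** *Put $\delta=2D_0+1$. There is $D$ such that, in any $\delta$-thick subgraph $\Delta$ of any $\mathcal G(x)$, near vertices are at distance at most $D$ in $\Delta$.*

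*Proof.* We first show that, for any two paths $\gamma,\gamma'$ in $\mathcal G(x)$ with the same endpoints, there is a third path with those endpoints whose vertices all lie within $2D_0$ of both.

By symmetry, assume that the maximal height on $\gamma$ is at most that on $\gamma'$. Let $z$ be a highest vertex of $\gamma$. Walk along $\gamma$ from its first vertex to $z$. Call a vertex a *record* if it is at least as high as all earlier ones. Consecutive records are near. As in (∗), each record $r$ is near the first vertex of $\gamma'$ of height at least $h(r)$. Now join consecutive records by paths of length at most $D_0$. Doing the same from the other endpoint gives the required path.

Let $\Delta$ be the union of the paths of length at most $\delta$ from a connected subgraph $\Gamma$. Let $u,v\in\Delta$ be near. Choose $u',v'\in\Gamma$ within distance $\delta$ of them in $\Delta$. Join $u'$ to $v'$ by a path $\gamma$ in $\Gamma$, and by a path $\gamma'$ in $\mathcal G(x)$ of length at most $2\delta+D_0$.

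The third path stays within $\delta-1$ of $\Gamma$, so it lies in $\Delta$. It also stays in the ball of radius $2\delta+3D_0$ about $u'$ in $\mathcal G(x)$. After loops are erased, its length is bounded in terms of $|S|$ and $D_0$ alone. ∎

*Proof of Theorem A.* Suppose that $H\le P_n$ is not EA and contains no copy of $F$. We may assume that $H$ is finitely generated. It is balanced by the ubiquity theorem.

Take $x_k$ and $\Delta_k$ from Proposition 3.1, with $\delta$ as in Lemma 5.2. Give $\Delta_k$ the height of $\mathcal G(x_k)$. We check the hypotheses of Theorem 4.1. Condition (A1) is Lemma 5.2.

Let $\omega\in\Omega$, and let $y_k\in[0,1)$ be the value of the germ $\omega_k$ at $x_k$. A path in $\Delta_{k+1}$ from the identity germ to $\omega_{k+1}$ projects to a path from the identity germ to $\omega_k$ with the same label $g$. Hence
$$y_k=g(x_k)\le g(x_{k+1})=y_{k+1}.$$
Each generator $s$ has finitely many breakpoints, so $\log_n s'(y_k^+)$ is eventually constant. This is (A3).

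Fix $C$. By monotonicity, there is $j$ such that all $y_k$ with $k\ge j$ lie in one $C$-cell. Let $k\ge j$. By Lemma 5.1(a), each vertex of $B_C(\omega_k)$ has the form $w\omega_k$, where $w$ is readable from $\omega_k$ in $\Delta_k$ and is affine on that cell. Suppose that two such words satisfy $w\omega_j=w'\omega_j$. Then they have the same right germ at $y_j$. So they agree on the cell, and $w\omega_k=w'\omega_k$. Thus $B_C(\omega_k)$ projects injectively into $\Delta_j$. This is (A2).

By Theorem 4.1, the morphisms $\Delta_{k+1}\to\Delta_k$ are eventually isomorphisms. This contradicts Proposition 3.1. ∎

## 6. The corollaries

A *section* of a group is a quotient of a subgroup. The next lemma uses a commutator argument from [8].

**Lemma 6.1.** *If $A\ne1$ is finitely generated and $A\wr\mathbb Z$ is a section of $A$, then $A$ is not EA.*

*Proof.* Let $\mathcal C$ be the class of groups that do not have $A$ as a section. It contains the trivial group and is closed under directed unions. Call a group $Q$ *good* if $N\in\mathcal C$ and $G/N\cong Q$ always imply $G\in\mathcal C$. Good groups are closed under extensions and directed unions.

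Finite and abelian groups are good. Indeed, suppose that $G/N$ is finite or abelian and $G\notin\mathcal C$. Then some $G_1\le G$ maps onto $A\wr\langle z\rangle$. The image of $N\cap G_1$ is normal, with finite or abelian quotient. For some $m\ge1$, it therefore contains $[a,z^m]$ for all $a$ in one coordinate copy of $A$. These commutators generate a subgroup of the base group that projects onto $A$. So $N\notin\mathcal C$.

By Chou [9], every EA group is obtained from finite and abelian groups using only extensions and directed unions. Hence every EA group is good, and so lies in $\mathcal C$. But $A\notin\mathcal C$. ∎

*Proof of Corollary B.* Suppose that $G\le P_n$ is finitely presented, non-abelian and contains no $F$. It is balanced, and it is EA by Theorem A. Choose an orbital $J=(a,b)$ on which $G$ is non-abelian. The slope at $a^+$ gives a homomorphism $\chi$ onto an infinite cyclic group.

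Bieri and Strebel [1] proved that a finitely presented group with an epimorphism $\chi$ to $\mathbb Z$ is an HNN extension of a finitely generated subgroup $B\le\ker\chi$, with stable letter $t$ mapping to a generator. Since $G$ has no non-abelian free subgroup, the extension is ascending. After possibly inverting $t$, we have $G=\langle B,t\rangle$ and $tBt^{-1}\le B$.

Let $\Sigma$ be the set of points of $J$ moved by $B$. It is nonempty and open, and $t\Sigma\subseteq\Sigma$. By balance, it has compact closure in $J$. So $t$ has a fixed point in $J$; let $c$ be the least one. Since $G$ does not fix $c$, we have $c\in\Sigma$. Thus $\Sigma$ meets $(a,c)$, and $t$ must move the points of $(a,c)$ towards $c$.

Let $J_1=(a_1,b_1)$ be the orbital of $B$ containing $c$. Then $tJ_1\subseteq J_1$. Choose $m\ge1$ with $t^m(\inf\Sigma)>a_1$, and put
$$A=B|_{J_1},\qquad A_1=(t^mBt^{-m})|_{J_1}\le A.$$
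The group $A_1$ is trivial near $a_1$. By balance and finite generation, it is supported in a compact subinterval of $J_1$. Some $g\in A$ moves that subinterval entirely to its right, so $\langle A_1,g\rangle\cong A_1\wr\mathbb Z$.

Restriction to $t^mJ_1$ maps $A_1$ onto a copy of $A$. Hence $A\wr\mathbb Z$ is a section of $A$. By Lemma 6.1, $A$ is not EA, a contradiction. ∎

*Proof of Corollary C.* Let $G\le T$ contain neither $F$ nor a non-abelian free group. Margulis [15] proved that a group of circle homeomorphisms without non-abelian free subgroups preserves a probability measure. The rotation number is then a homomorphism on $G$, and its kernel $N$ fixes the support of the measure pointwise.

Take a point $z$ of the support. Each finitely generated subgroup of $[N,N]$ is the identity near $z$. It therefore fixes a dyadic point and embeds in $F$, so it is EA by Theorem A. Hence $[N,N]$, $N$ and $G$ are EA. ∎

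*Proof of Corollary D.* By [17], $F$ is non-amenable. So an amenable group contains neither $F$ nor a non-abelian free group. Apply Theorem A and Corollary C, and recall that EA groups are amenable. ∎
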